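\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}{Lemma}[subsection]
\newtheorem*{question}{Question}
\newtheorem*{propertya}{Property A}
\newtheorem*{propertyb}{Property B}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{op}{Open Problem}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\def\QQQ{\mathcal{Q}}
\def\TTT{\mathcal{T}}
\def\UUU{\mathcal{U}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Prob}{Prob}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Superuniform geodesics]
{Superuniform geodesics\\ on surfaces of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{geodesics, negative curvature, discrepancy, superuniformity}
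\subjclass[2020]{11K38, 37D40}

\begin{document}

\begin{abstract}
A typical geodesic on a closed surface of negative curvature is uniformly distributed, with an error term of square-root size. We show that every such surface also carries \textit{superuniform} geodesics. Up to time $T$, they spend the expected amount of time in every disc and every small geodesic triangle, with an error $O((\log T)^4)$ that is uniform in the test set.

The starting point can be prescribed, and the good initial directions have Hausdorff dimension $1$ in every arc. There are also arbitrarily long closed geodesics with error $O((\log L)^3)$, where $L$ is the length. We assume neither constant curvature nor arithmetic structure.

The proof expresses the error as a scalar product of two vectors, one depending on the geodesic and the other on the test set. The first vector is then kept under control by linear feedback, applied in two rounds to the symbolic code of the geodesic.
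\end{abstract}

\maketitle

\section{Time-quantitative uniformity}

\subsection{From square-root error to superuniformity}\label{sec1}

How evenly can a single geodesic be spread over a surface? We study this question on surfaces where the geodesic flow is chaotic.

Let $M$ be a closed connected smooth Riemannian surface, and let $m$ denote area, normalized so that $m(M)=1$. All geodesics have unit speed. For a curve $\gamma$, defined on a time interval of length $|\gamma|$, and a test set $A\subset M$, the \textit{error} is
\[
D(\gamma;A)=\int\one_A(\gamma(t))\,dt-|\gamma|\,m(A).
\]

We use two kinds of test sets. A \textit{disc} is a closed metric ball of any radius $r\ge0$. A \textit{triangle} is the convex hull of three points at mutual distances at most~$\rho$, where $\rho$ is one tenth of the injectivity radius. Degenerate triangles are allowed, and larger polygons can be cut into triangles. Let $\TTT$ be the family of all discs and triangles, and for a half-infinite geodesic $\gamma$ write
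\[
\Delta(\gamma;T)=\sup_{A\in\TTT}\bigl|D(\gamma|_{[0,T]};A)\bigr|.
\]
Borrowing a word from Beck~\cite{Be}, we call $\gamma$ \textit{superuniform} if $\Delta(\gamma;T)$ grows at most like a power of $\log T$.

The familiar examples are flat. On the square torus, a line of badly approximable slope has $\Delta(\gamma;T)=O(\log T)$. This comes from Koksma's inequality and the classical discrepancy estimate for an irrational rotation. For typical slopes and more general test sets, see Beck~\cite{Be} and Goering and Weiss~\cite{GW}. Beck, Donders and Yang~\cite{BDY} have found superuniform geodesics on some flat surfaces of higher genus as well.

Negative curvature looks far less promising, since a typical geodesic there behaves like a random path. The integral of a smooth test function along it obeys the law of the iterated logarithm~\cite{DP}, and by Liv\v{s}ic's theorem and~\cite{GK} the variance is positive unless the function is constant. A radial bump function is an average of indicator functions of discs. Hence almost every geodesic has $\Delta(\gamma;T)\ge\sqrt{T}$ for arbitrarily large~$T$. This leaves room for exceptions.

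\begin{question}
Does a closed surface of negative curvature carry a superuniform geodesic?
\end{question}

This is the version for geodesic flows of a problem going back to Korobov~\cite{Ko}, who asked how small the discrepancy of an orbit of $x\mapsto qx\bmod1$ can be. For that map, Levin~\cite{Le} has constructed an orbit with counting error $O((\log N)^2)$. His construction depends on the linear algebra of digits, which has no counterpart on a curved surface. For geodesics, the closest work known to us is that of Basmajian, Parlier and Souto~\cite{BPS}, who construct $\eps$-dense closed geodesics of length $O(\eps^{-1}\log\eps^{-1})$ on hyperbolic surfaces. That result concerns density, and gives no estimate for the time spent in a test set. We have not found the Question in print in this form, nor any bound $\Delta(\gamma;T)=O(T^{\alpha})$ with $\alpha<1/2$ on a surface of negative curvature.

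The answer is yes for \textit{every} such surface.

\begin{thm}\label{thm1}
Let $M$ be a closed connected smooth surface of negative curvature. There is a constant $C=C(M)$ with the following property. Let $P\in M$ be any point, and let $I$ be any non-empty open arc of directions at~$P$. Then the directions in $I$ for which the geodesic $\gamma$ starting from $P$ satisfies
\[
\Delta(\gamma;T)\le C(\log T)^4
\quad\mbox{for all sufficiently large $T$}
\]
form a set of Hausdorff dimension~$1$.
\end{thm}

In terms of dimension, then, the good directions are as plentiful as the badly approximable slopes on the torus. For closed geodesics we save one logarithm.

\begin{thm}\label{thm2}
Let $M$ be as in Theorem~\ref{thm1}. There is a constant $C=C(M)$, and there are primitive closed geodesics of arbitrarily large length~$L$, such that
\[
|D(\gamma;A)|\le C(\log L)^3
\]
for every arc $\gamma$ of the closed geodesic with $|\gamma|\le L$ and every $A\in\TTT$.
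\end{thm}

There are two difficulties. The first is that the test sets have sharp boundaries. If we divide $M$ into cells of diameter about $2^{-k}$, then the boundary of a disc meets about $2^k$ cells, and adding up the errors of these cells loses a power of~$T$. We avoid this loss in Section~\ref{sec2}, by converting the problem to one about sums of vectors. Such sums are controlled in Section~\ref{sec3}.

The second difficulty is that the pieces of a geodesic cannot be chosen freely, as each piece depends on its neighbors. This is overcome in Section~\ref{sec4}, where we also prove Theorem~\ref{thm2}. Theorem~\ref{thm1} is proved in Section~\ref{sec5}, and other test sets are discussed in Section~\ref{sec6}.

From now on $M$ has negative curvature. The constants $c_1,c_2,\ldots,$ and those implicit in the symbols $O$, $\ll$ and $\asymp$, depend only on $M$ unless we say otherwise.

\subsection{Converting arcs and test sets to vectors}\label{sec2}

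For $E\subset M$, let $N(E,\delta)$ be the set of points at distance at most $\delta$ from~$E$. It is empty if $E$ is empty. We need only two facts about the test sets: their boundaries are thin, and there are not too many essentially different ones.

\begin{propertya}
For every $A\in\TTT$ and $\delta>0$, we have $m(N(\partial A,\delta))\ll\delta$.
\end{propertya}

\begin{propertyb}
For every $0<\delta\le1/2$, there is a subfamily $\TTT_\delta\subset\TTT$ of at most $\delta^{-O(1)}$ sets such that every $A\in\TTT$ coincides with some $B\in\TTT_\delta$ outside $N(\partial B,\delta)$.
\end{propertyb}

\begin{lem}\label{lem21}
The family $\TTT$ has Properties A and~B.
\end{lem}

\begin{proof}
Let $A$ be a disc with center $x$ and radius $r\le\diam M$. Every point of $N(\partial A,\delta)$ has distance between $r-\delta$ and $r+\delta$ from~$x$, so Property~A follows on using geodesic polar coordinates.

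For Property~B, take the centers from a $(\delta/4)$-net and the radii from the multiples of~$\delta/4$. This gives $O(\delta^{-3})$ discs. Let $x'$ be a point of the net within $\delta/4$ of~$x$. If $r<\delta/4$, take $B=\{x'\}$. Otherwise let $B$ have center $x'$, and as radius the largest multiple of $\delta/4$ not exceeding $r-\delta/4$. Then $B\subset A\subset N(B,\delta)$, so that $A\setminus B\subset N(\partial B,\delta)$.

The boundary of a triangle consists of three arcs of bounded length, which gives Property~A. For Property~B, choose a $\min\{\delta,\rho\}$-net in the set of allowed triples of vertices. It has $O(\delta^{-6})$ elements. A triangle $A$ and its neighbor $B$ from the net lie in a disc of radius $3\rho$, which we lift to the universal cover. The distance between two geodesics there is a convex function, so corresponding points of corresponding sides are within $\delta$ of each other. The two boundary loops are therefore homotopic within $N(\partial B,\delta)$. They have the same winding number about any point outside this set, and so such a point lies in $A$ precisely when it lies in~$B$.
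\end{proof}

Take a smooth triangulation of $M$, identify each face with a Euclidean triangle by a bi-Lipschitz map, and repeatedly divide each triangle into four by joining the midpoints of the sides. After allocating the boundary points, we obtain nested Borel partitions $\QQQ_0,\QQQ_1,\QQQ_2,\ldots$ of $M$ into \textit{cells}, where
\begin{equation}\label{eqcells}
\diam Q\le c_12^{-k}
\quad\mbox{and}\quad
m(Q)\asymp4^{-k}
\quad\mbox{for every $Q\in\QQQ_k$}.
\end{equation}
We call $k$ the \textit{level} of the cell.

Fix an integer $n\ge1$, and put $\delta=2^{-n}$. Consider the Euclidean space with one orthonormal basis vector $e_Q$ for each cell $Q$ of each level $0\le k\le n$. To a geodesic arc $\gamma$ we attach the vector
\[
V(\gamma)=\sum_{k=0}^n\sum_{Q\in\QQQ_k}2^{k/2}D(\gamma;Q)\,e_Q.
\]
The weights $2^{k/2}$ are chosen so that the next two lemmas hold simultaneously.

\begin{lem}\label{lem22}
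Every geodesic arc $\gamma$ satisfies $\|V(\gamma)\|\ll(1+|\gamma|)\sqrt{n}$.
\end{lem}

\begin{proof}
Let $t(Q)$ be the time that $\gamma$ spends in $Q\in\QQQ_k$. An arc of length at most $\rho$ is a shortest path, so it spends time at most $\diam Q$ in~$Q$. Hence $t(Q)\ll(1+|\gamma|)2^{-k}$. The numbers $t(Q)$ add up to $|\gamma|$ and the numbers $m(Q)$ add up to~$1$, so
\[
\sum_{Q\in\QQQ_k}2^kD(\gamma;Q)^2
\le2^k\sum_{Q\in\QQQ_k}\bigl(t(Q)^2+|\gamma|^2m(Q)^2\bigr)
\ll(1+|\gamma|)^2.
\]
Now sum over the $n+1$ levels.
\end{proof}

\begin{lem}\label{lem23}
There is a set $\UUU$ of at most $e^{O(n)}$ vectors, each of norm $O(\sqrt{n})$, with the following property. For every $A\in\TTT$, there are Borel sets $A^-\subset A\subset A^+$ and vectors $u^-,u^+\in\UUU$ such that

\emph{(i)} $\one_{A^-}(y)\le\one_A(x)\le\one_{A^+}(y)$ whenever $d(x,y)\le2\delta$;

\emph{(ii)} $m(A^+\setminus A^-)\ll\delta$; and

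\emph{(iii)} $D(\gamma;A^\pm)=\langle u^\pm,V(\gamma)\rangle$ for every geodesic arc~$\gamma$.
\end{lem}

\begin{proof}
Choose $B\in\TTT_\delta$ for $A$ by Property~B. Call a cell \textit{inner} if it lies in $B\setminus N(\partial B,3\delta)$, and \textit{outer} if it is disjoint from $B\cup N(\partial B,3\delta)$. Call it \textit{doubtful} otherwise. A doubtful cell either meets $N(\partial B,3\delta)$, or meets both $B$ and its complement. In both cases, if its level is $k\le n$, then it lies in $N(\partial B,(3+c_1)2^{-k})$. By Property~A and \eqref{eqcells}, the doubtful cells of level $k$ have total area $O(2^{-k})$, and there are $O(2^k)$ of them.

Let $A^-$ be the union of the inner cells of level~$n$, and let $A^+$ be the union of the inner and the doubtful cells of level~$n$. Then (ii) holds. If $y\in A^-$ and $d(x,y)\le2\delta$, then a shortest path from $y$ to $x$ avoids $N(\partial B,\delta)$. Thus $x\in B\setminus N(\partial B,\delta)\subset A$. In the same way, $y\notin A^+$ implies $x\notin A$. This proves (i), and the case $x=y$ gives $A^-\subset A\subset A^+$.

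Next write $A^\pm$ as the disjoint union of the maximal cells that it contains, and define
\[
u^\pm=\sum_{k=0}^n\ \sum_{\substack{Q\in\QQQ_k\\ \text{maximal in }A^\pm}}2^{-k/2}e_Q.
\]
The error is additive in the test set, so (iii) holds. The parent of a maximal cell of level $k\ge1$ meets both $A^\pm$ and its complement, and is therefore doubtful. It follows that there are $O(2^k)$ maximal cells of level~$k$, whence $\|u^\pm\|^2\ll n$. Finally, $u^\pm$ depends only on~$B$, so at most $2|\TTT_\delta|\le e^{O(n)}$ vectors arise.
\end{proof}

\begin{remark}
Bounding discrepancy by factoring through a Euclidean space is a well-known device; see Matou\v{s}ek, Nikolov and Talwar~\cite{MNT}. It costs only logarithms here because the orbit and the boundary of the test set are both curves, and so meet about the same number of cells. Some such restriction on the dimension is to be expected. On a torus of dimension at least~$4$, every curve has errors of power size; see Drmota~\cite{Dr}.
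\end{remark}

\subsection{Balancing by linear feedback}\label{sec3}

A sum of $J$ independent random vectors usually has size about~$\sqrt{J}$. We can do much better if each new vector is given a slight preference to point against the current sum.

The lemma below is a variant of the self-balancing walk of Alweiss, Liu and Sawhney~\cite{ALS}, with random signs replaced by arbitrary distributions of mean zero. The idea of reducing discrepancy by a bounded change of density appears in the work of Dwivedi, Feldheim, Gurel-Gurevich and Ramdas~\cite{DFGR}. We give the proof in full.

\begin{lem}\label{lem31}
For $1\le j\le J$, let $p_j$ be a probability distribution on a finite set~$\Omega_j$, and let $v_j$ be a function from $\Omega_j$ to a fixed Euclidean space such that
\[
\|v_j(x)\|\le R
\quad\mbox{and}\quad
\sum_{x\in\Omega_j}p_j(x)v_j(x)=0.
\]
Let $\UUU$ be a finite set of vectors, and put $Z=|\UUU|+\sum_j|\Omega_j|$ and $h=8\log(4JZ)$. Then there is a random sequence $x_1\in\Omega_1,\ldots,x_J\in\Omega_J$ which always satisfies
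\begin{equation}\label{eqbal}
\Bigl|\Bigl\langle u,\sum_{j=1}^iv_j(x_j)\Bigr\rangle\Bigr|\le hR\|u\|
\quad\mbox{for every $u\in\UUU$ and $i\le J$},
\end{equation}
and such that for every $i\le J$ and any prescribed values $y_1,\ldots,y_i$,
\begin{equation}\label{eqspread}
\Prob(x_1=y_1,\ldots,x_i=y_i)\le2^{i+1}\prod_{j=1}^ip_j(y_j).
\end{equation}
\end{lem}

\begin{proof}
We may assume that $R=1$. Let $E$ be the set of unit vectors in the directions of the non-zero vectors among the members of $\UUU$ and the values $v_j(x)$. Then $|E|\le Z$. Call a vector $S$ \textit{safe} if $|\langle e,S\rangle|\le h$ for every $e\in E$.

Start with $S_0=0$. If $S_{j-1}$ is not safe, we stop. If it is safe, we choose $x_j=x$ with probability
\begin{equation}\label{eqtilt}
p_j(x)\Bigl(1-\frac{\langle S_{j-1},v_j(x)\rangle}{h}\Bigr),
\end{equation}
and put $S_j=S_{j-1}+v_j(x_j)$. The numbers \eqref{eqtilt} lie between $0$ and $2p_j(x)$, and add up to $1$ since $v_j$ has mean zero.

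Let $\Lambda_j(u)$ be the expectation of $\exp\langle u,S_j\rangle$, where this quantity is taken to be $0$ if the process stops before $S_j$ is defined. We claim that
\begin{equation}\label{eqmgf}
\Lambda_j(u)\le\exp(2h\|u\|^2)
\quad\mbox{whenever $\|u\|\le1$}.
\end{equation}
This is clear for $j=0$. For the inductive step, consider the covariance matrix
\[
K=\sum_{x\in\Omega_j}p_j(x)v_j(x)v_j(x)^{\mathsf T}.
\]
It is not random, and its eigenvalues lie in $[0,1]$. We have $e^a\le1+a+a^2$ for $|a|\le1$. Hence the mean of $\exp\langle u,v_j\rangle$ under \eqref{eqtilt} is at most
\[
1-\frac{\langle Ku,S_{j-1}\rangle}{h}+2\langle u,Ku\rangle
\le\exp\Bigl(-\frac{\langle Ku,S_{j-1}\rangle}{h}+2\langle u,Ku\rangle\Bigr).
\]
With $u'=u-Ku/h$, this gives
\[
\Lambda_j(u)\le\exp(2\langle u,Ku\rangle)\,\Lambda_{j-1}(u').
\]
Since $\|Ku\|^2\le\langle u,Ku\rangle$ and $h\ge1$, we also have
\[
\|u'\|^2\le\|u\|^2-\frac{\langle u,Ku\rangle}{h}.
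\]
The inductive hypothesis therefore applies to~$u'$, and \eqref{eqmgf} follows.

Now take $u=\pm e/4$, where $e\in E$. By Markov's inequality, the probability that $S_j$ is defined and $|\langle e,S_j\rangle|>h$ is at most $2\exp(-h/8)$. As $2JZ\exp(-h/8)=1/2$, all of $S_1,\ldots,S_J$ are defined and safe with probability at least~$1/2$. Condition on this event. Then \eqref{eqbal} holds. In \eqref{eqspread}, a factor $2^i$ comes from \eqref{eqtilt}, and the remaining factor $2$ from the conditioning.
\end{proof}

\begin{remark}
It is essential that $p_j$ and $v_j$ are fixed before the process begins. If they could depend on the earlier choices, then $v_j$ could always be a unit vector perpendicular to $S_{j-1}$, forcing $\|S_J\|=\sqrt{J}$. This is why the lemma cannot simply be applied to consecutive pieces of a geodesic.
\end{remark}

\subsection{Building a long geodesic in two rounds}\label{sec4}

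Let $SM$ be the unit tangent bundle of~$M$, with geodesic flow $\phi_t$ and normalized Liouville measure~$\lambda$. The projection of $\lambda$ to $M$ is~$m$.

We use the standard symbolic description of this flow. The coding is due to Bowen~\cite{B1} and Ratner~\cite{Ra}. By Bowen and Ruelle~\cite{BR}, the Liouville measure corresponds to the Gibbs measure of a H\"older potential. For the properties (iv) and (v) of Gibbs measures, see Bowen~\cite[Chapter~1]{B2}.

A word is \textit{admissible} if it occurs in some sequence of the subshift. We write $\mu[w]$ for the measure of the set of sequences in which the word $w$ occurs at a given position.

\begin{theorema}
There exist a topologically mixing two-sided subshift of finite type $(\Sigma,\sigma)$, a $\sigma$-invariant probability measure~$\mu$, continuous maps $\pi:\Sigma\to SM$ and $r:\Sigma\to(0,\infty)$, and constants $c_2>1$ and $0<\theta<1$, such that the following hold.

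\emph{(i)} We have $\phi_{r(\omega)}\pi(\omega)=\pi(\sigma\omega)$, and every orbit of the flow meets $\pi(\Sigma)$.

\emph{(ii)} If $\omega_i=\omega'_i$ for all $|i|\le\ell$, then
\[
d(\pi(\omega),\pi(\omega'))+|r(\omega)-r(\omega')|\le c_2\theta^\ell.
\]

\emph{(iii)} For every bounded Borel function $\psi$ on $SM$,
\[
\int_\Sigma\int_0^{r(\omega)}\psi(\phi_t\pi(\omega))\,dt\,d\mu(\omega)
=\int_\Sigma r\,d\mu\int_{SM}\psi\,d\lambda.
\]

\emph{(iv)} Admissible words have positive measure, and if $vw$ is admissible, then
\[
c_2^{-1}\mu[v]\mu[w]\le\mu[vw]\le c_2\mu[v]\mu[w].
\]

\emph{(v)} For all words $v$ and $w$, with $z$ running over the words of length~$\ell$,
\[
\Bigl|\sum_z\mu[vzw]-\mu[v]\mu[w]\Bigr|\le c_2\theta^\ell\mu[v]\mu[w].
\]
\end{theorema}

Thus a sequence $\omega\in\Sigma$ describes the geodesic with initial vector $\pi(\omega)$, and the letter $\omega_i$ accounts for a piece of it of length $r(\sigma^i\omega)\asymp1$. Since the subshift is mixing, any two admissible words can be joined into an admissible word by a \textit{connector} of some fixed length.

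Fix a positive integer $c_3$ with $\theta^{c_3}\le1/4$. For a large integer~$n$, put
\[
\delta=2^{-n},
\qquad
J=2^n,
\qquad
\ell=c_3n,
\]
so that $\theta^\ell\le\delta^2$. A \textit{block} is an admissible word of length~$4\ell$. There are at most $e^{O(n)}$ blocks. The next lemma is the main step for both theorems.

\begin{lem}\label{lem41}
For every sufficiently large~$n$, there is a random admissible word
\[
W_n=a_0b_1a_1b_2a_2\ldots b_Ja_J,
\]
made up of $2J+1$ blocks, with the following properties.

\emph{(i)} Let $\gamma:[0,T_n]\to M$ be the geodesic arc corresponding to an occurrence of $W_n$ in any sequence of~$\Sigma$. Let $\beta$ be any curve with $d(\beta(t),\gamma(t))\le\delta$ for $0\le t\le T_n$. Then for every possible value of~$W_n$,
\[
\bigl|D(\beta|_{[0,T]};A)\bigr|\ll n^3
\quad\mbox{for all $0\le T\le T_n$ and $A\in\TTT$}.
\]

\emph{(ii)} For $1\le i\le J$, any prescribed values of $b_1,a_1,\ldots,b_i,a_i$ occur with probability at most $c_4^i\prod_{j=1}^i\mu[b_j]\mu[a_j]$.
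\end{lem}

\begin{proof}
We choose all the blocks $a_j$ in a first round, and fill in the blocks $b_j$ in a second round. In the first round we balance the \textit{expected} effect of each $a_j$ on its two unknown neighbors.

We begin by attaching a vector to a pair of adjacent blocks. If $ab$ is admissible, its \textit{core} is the word of length $6\ell$ left after deleting the first $\ell$ and the last $\ell$ letters. For $\omega\in\Sigma$, let $\gamma_\omega$ be the arc accounted for by the letters $\omega_{2\ell},\ldots,\omega_{6\ell-1}$. If $\omega_0\ldots\omega_{8\ell-1}=ab$, this arc runs from the middle of $a$ to the middle of~$b$. Let $F(a,b)$ be the $\mu$-average of $V(\gamma_\omega)$ over all $\omega$ for which $\omega_\ell\ldots\omega_{7\ell-1}$ is the core of~$ab$.

By Lemma~\ref{lem22}, these vectors have norm at most~$R$, where $R\ll n^{3/2}$. By Theorem~A(iii) and the invariance of~$\mu$, every coordinate of $V(\gamma_\omega)$ has $\mu$-average zero, so
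\begin{equation}\label{eqmean}
\sum_{a,b}\mu[ab]F(a,b)=0.
\end{equation}
Here and below, terms involving inadmissible words are omitted.

Next we compute the expected effect of a block. For any two blocks $a$ and~$a'$, Theorem~A(v) gives
\begin{equation}\label{eqgap}
\sum_b\mu[aba']=(1+O(\delta))\mu[a]\mu[a']\ge\tfrac12\mu[a]\mu[a'].
\end{equation}
We may therefore define a distribution on the blocks that fit between $a$ and $a'$ by
\[
q(b\mid a,a')=\frac{\mu[aba']}{\sum_{b'}\mu[ab'a']}.
\]
Write
\[
G(a,b,a')=F(a,b)+F(b,a'),
\qquad
H(a,a')=\sum_bq(b\mid a,a')G(a,b,a'),
\]
and
\[
f(a)=\sum_b\frac{\mu[ab]}{\mu[a]}F(a,b),
\qquad
g(a')=\sum_b\frac{\mu[ba']}{\mu[a']}F(b,a').
\]
We claim that the influences of $a$ and $a'$ separate, in the sense that
\begin{equation}\label{eqsplit}
\|H(a,a')-f(a)-g(a')\|\ll\delta R.
\end{equation}
To see this, write $b=b^*z$, where $z$ consists of the last $\ell$ letters. The vector $F(a,b)$ does not depend on~$z$. By Theorem~A(v) and \eqref{eqgap},
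\[
\sum_zq(b^*z\mid a,a')=(1+O(\delta))\frac{\mu[ab^*]}{\mu[a]}.
\]
Hence the $q$-average of $F(a,b)$ differs from $f(a)$ by a vector of norm $O(\delta R)$. The vector $F(b,a')$ does not depend on the first $\ell$ letters of~$b$, and the same argument compares its $q$-average with $g(a')$. This proves \eqref{eqsplit}.

\textit{First round.} Fix any block~$a_0$. By \eqref{eqmean}, both $f$ and $g$ have mean zero under the distribution $\mu[a]$. Apply Lemma~\ref{lem31} with $p_j(a)=\mu[a]$ and $v_j=f+g$ for every~$j$, and with the set $\UUU$ of Lemma~\ref{lem23}. Here $h\ll n$ and $\|u\|\ll\sqrt{n}$. We obtain blocks $a_1,\ldots,a_J$ such that
\begin{equation}\label{eqround1}
\Bigl|\Bigl\langle u,\sum_{j=1}^i\bigl(f(a_j)+g(a_j)\bigr)\Bigr\rangle\Bigr|\ll n\cdot n^{3/2}\cdot n^{1/2}=n^3
\end{equation}
for every $u\in\UUU$ and $i\le J$.

\textit{Second round.} Now keep $a_0,\ldots,a_J$ fixed, and put
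\[
p_j(b)=q(b\mid a_{j-1},a_j),
\qquad
v_j(b)=G(a_{j-1},b,a_j)-H(a_{j-1},a_j),
\]
where $b$ runs over the blocks for which $a_{j-1}ba_j$ is admissible. The function $v_j$ has mean zero and norm at most~$4R$. Moreover, neither $p_j$ nor $v_j$ depends on any other choice made in this round. A second application of Lemma~\ref{lem31} gives blocks $b_1,\ldots,b_J$ such that
\begin{equation}\label{eqround2}
\Bigl|\Bigl\langle u,\sum_{j=1}^i\bigl(G(a_{j-1},b_j,a_j)-H(a_{j-1},a_j)\bigr)\Bigr\rangle\Bigr|\ll n^3
\end{equation}
for every $u\in\UUU$ and $i\le J$. The resulting word $W_n$ is admissible, because $\Sigma$ is of finite type and $n$ is large.

By \eqref{eqsplit} and $J\delta=1$, the two sums
\[
\sum_{j=1}^iH(a_{j-1},a_j)
\quad\mbox{and}\quad
\sum_{j=1}^i\bigl(f(a_j)+g(a_j)\bigr)
\]
differ by a vector of norm $O(R)$. Combining \eqref{eqround1} and \eqref{eqround2}, we conclude that
\begin{equation}\label{eqtotal}
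\Bigl|\Bigl\langle u,\sum_{j=1}^i\bigl(F(a_{j-1},b_j)+F(b_j,a_j)\bigr)\Bigr\rangle\Bigr|\ll n^3
\end{equation}
for every $u\in\UUU$ and $i\le J$.

We now return from vectors to the curve~$\beta$. Let $A\in\TTT$, and take $A^\pm$ and $u^\pm$ from Lemma~\ref{lem23}. Let $a$ and $b$ be any two consecutive blocks of~$W_n$, and let $\beta'$ be the part of $\beta$ traced out while $\gamma$ runs from the middle of $a$ to the middle of~$b$. Let $\omega$ be any of the sequences in the average defining $F(a,b)$.

Both this part of $\gamma$ and the arc $\gamma_\omega$ consist of $4\ell$ pieces, one for each letter. The codes of corresponding pieces agree for $\ell$ letters on either side. The flow is Lipschitz over bounded times, so by Theorem~A(ii), and for large~$n$, corresponding pieces differ in length by at most~$\delta$, and stay within $\delta$ of each other when started simultaneously. Each piece of $\beta'$ thus stays within $2\delta$ of the corresponding piece of~$\gamma_\omega$. By Lemma~\ref{lem23}(i) and (ii),
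\[
D(\gamma_\omega;A^-)-O(n\delta)\le D(\beta';A)\le D(\gamma_\omega;A^+)+O(n\delta).
\]
Averaging over $\omega$ and using Lemma~\ref{lem23}(iii), we obtain
\begin{equation}\label{eqsandwich}
\langle u^-,F(a,b)\rangle-O(n\delta)\le D(\beta';A)\le\langle u^+,F(a,b)\rangle+O(n\delta).
\end{equation}
Any initial part of $\beta$ consists of the first $2i$ parts~$\beta'$, for some $0\le i\le J$, together with at most two leftover parts of duration $O(n)$. Summing \eqref{eqsandwich} and applying \eqref{eqtotal} proves~(i).

Finally, apply \eqref{eqspread} to the first round, and then to the second round conditionally on the first. The probability in (ii) is at most
\[
4^{i+1}\prod_{j=1}^i\mu[a_j]\,q(b_j\mid a_{j-1},a_j).
\]
By Theorem~A(iv) and \eqref{eqgap}, we have $q(b\mid a,a')\le2c_2^2\mu[b]$. This proves~(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Take any value of $W_n$, join its end to its beginning by a connector, and repeat periodically. This sequence describes a closed geodesic of length $L'\asymp n2^n$. By Lemma~\ref{lem41}(i), each of its initial arcs of length at most $L'$ has error $O(n^3)$ for every test set. Taking sums and differences, we get the same bound for every arc of length at most~$L'$.

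Suppose that this closed geodesic runs $k$ times round a primitive one, of length $L=L'/k$. An arc of length $\rho$ on it is a degenerate triangle. It has area zero, and is occupied for time at least~$k\rho$. Hence $k\ll n^3$. It follows that $L\gg2^n/n^2$, so $L\to\infty$ and $n\ll\log L$.
\end{proof}

\subsection{Superuniform geodesics from a given point}\label{sec5}

To obtain one superuniform geodesic, it is enough to write down the words $W_n$ one after another. To prescribe the starting point and to measure the set of good directions, we need two classical facts about the universal cover $\widetilde{M}$. For the first, see Heintze and Im Hof~\cite{HI}. The second expresses the $C^1$ regularity of the weak stable foliation of a negatively curved surface, which goes back to Hopf; see Hirsch and Pugh~\cite{HP}.

\begin{theoremb}
Fix $\widetilde{P}\in\widetilde{M}$. For every $\xi\in S\widetilde{M}$, there is a unique direction $\Theta(\xi)$ at $\widetilde{P}$ whose ray stays at bounded distance from the ray of~$\xi$.

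\emph{(i)} After a suitable shift of time, the distance between these two rays tends to zero exponentially fast.

\emph{(ii)} The map $\Theta$ is constant on orbits of the geodesic flow, and is a $C^1$ submersion from $S\widetilde{M}$ onto the circle of directions at~$\widetilde{P}$.
\end{theoremb}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\widetilde{P}$ be a lift of~$P$. By Theorem~A(i), there are a sequence $\omega^0\in\Sigma$ and a lift of $\pi(\omega^0)$ whose image under $\Theta$ lies in~$I$. For a large integer~$s$, let
\[
X=\{\omega\in\Sigma:\omega_i=\omega^0_i\mbox{ for all }|i|\le s\}.
\]
The set $\pi(X)$ has small diameter, so our lift extends to a continuous lift $\widetilde{\pi}:X\to S\widetilde{M}$. We fix $s$ so large that $\Phi=\Theta\circ\widetilde{\pi}$ maps $X$ into~$I$.

Define a random sequence $\omega\in X$ as follows. It agrees with $\omega^0$ in all positions $i\le s$. It then continues with independent words $W_{n_0},W_{n_0+1},W_{n_0+2},\ldots$ from Lemma~\ref{lem41}, joined by connectors chosen according to a fixed rule.

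We show first that every outcome gives a good direction. Let $\gamma$ be the geodesic described by~$\omega$, and let $\beta$ be the geodesic from $P$ with direction $\Phi(\omega)$, with time shifted as in Theorem~B(i). For large~$n$, the word $W_n$ is reached at a time of order $n2^n$. Hence, for all large~$n$, the distance between $\beta$ and $\gamma$ is at most $2^{-n}$ throughout~$W_n$, and Lemma~\ref{lem41}(i) applies to~$\beta$. The finitely many earlier words and the time shift contribute a bounded error. For all sufficiently large~$T$, the total error up to time $T$ is therefore
\[
\ll\sum_{n\le\log_2T}n^3\ll(\log T)^4,
\]
uniformly in $A\in\TTT$, with an implicit constant depending only on~$M$.

It remains to show that the random direction $\Phi(\omega)$ is well spread out. From here on, constants may also depend on $s$ and on the chosen lifts.

Let $w$ be a possible value of the word $\omega_{-s}\ldots\omega_N$, where $N$ is large. Suppose that position $N$ falls in $W_n$ or in the connector following it, so that $N\asymp n2^n$. Then $w$ consists of $O(2^n)$ complete pairs of blocks $b_ja_j$, together with $O(n^2)$ other letters. Let $\Pi$ be the product of the measures of the blocks in these pairs. By Lemma~\ref{lem41}(ii), the probability of $w$ is at most $e^{O(2^n)}\Pi$. By Theorem~A(iv), we have $\mu[w]\ge e^{-O(2^n)}\Pi$. Thus
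\begin{equation}\label{eqcyl}
\Prob(\omega_{-s}\ldots\omega_N=w)\le e^{O(N/\log N)}\mu[w].
\end{equation}

Next, suppose that $\omega',\omega''\in X$ agree in the positions $-s,\ldots,N$. We claim that
\begin{equation}\label{eqangle}
\mbox{the angle between $\Phi(\omega')$ and $\Phi(\omega'')$ is $O(e^{-c_5N})$},
\end{equation}
where $c_5>0$. By Theorem~A(ii), the vectors $\pi(\sigma^i\omega')$ and $\pi(\sigma^i\omega'')$ are within $c_2\theta^s$ of each other for $0\le i\le N-s$. The same holds for their lifts along the two orbits, by induction on~$i$. Indeed, after one more letter the lifts are still within $O(\theta^s)$ of each other, and if $s$ was chosen large enough, two lifts as close as this realize the distance in~$SM$.

The two geodesics in $\widetilde{M}$ therefore pass close to a common point at distance $\gg N$ from~$\widetilde{P}$. The distance between two asymptotic rays is convex and bounded, hence non-increasing. So the rays from $\widetilde{P}$ with directions $\Phi(\omega')$ and $\Phi(\omega'')$ both pass within bounded distance of this point. The curvature is bounded above by a negative constant, and comparison with a hyperbolic plane gives \eqref{eqangle}.

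Now let $I'$ be any arc of directions of small length~$\eps$, and let $I''$ be the concentric closed arc of length~$3\eps$. Choose $N\asymp\log(1/\eps)$ such that the angle in \eqref{eqangle} is at most~$\eps$. Every cylinder in $X$ on the positions $-s,\ldots,N$ that meets $\Phi^{-1}(I')$ then lies in $Y=\Phi^{-1}(I'')$. Summing \eqref{eqcyl} over these cylinders, we obtain
\[
\Prob(\Phi(\omega)\in I')\le e^{O(N/\log N)}\mu(Y).
\]
The vectors $\phi_t\widetilde{\pi}(\omega')$, with $\omega'\in Y$ and $0\le t\le r(\omega')$, lie in the intersection of $\Theta^{-1}(I'')$ with a fixed compact set. By Theorem~B(ii), this intersection has volume $O(\eps)$, and hence so has its projection to~$SM$. Applying Theorem~A(iii) to the indicator function of the projection gives $\mu(Y)\ll\eps$. We conclude that, uniformly in~$I'$,
\[
\Prob(\Phi(\omega)\in I')\le\eps^{1-o(1)}
\quad\mbox{as $\eps\to0$}.
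\]
The possible values of $\Phi(\omega)$ form a compact set of good directions in~$I$. By the mass distribution principle, this set has Hausdorff dimension~$1$.
\end{proof}

\subsection{Other test sets}\label{sec6}

The shape of the test sets enters Lemma~\ref{lem41} only through Properties A and~B, and these survive when we take the union of two families. The same proofs therefore give the following.

\begin{thm}\label{thm3}
Theorems \ref{thm1} and~\ref{thm2} remain true if $\TTT$ is enlarged by any family of Borel sets with Properties A and~B. The constant $C$ then depends also on this family.
\end{thm}

For instance, we may add any finite collection of regions, each bounded by finitely many rectifiable curves.

We do not claim that our exponents are best possible, and we prove no lower bound.

\begin{op}
Does every closed surface of negative curvature carry a geodesic with $\Delta(\gamma;T)=O(\log T)$, as the square torus does?
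\end{op}

On the torus, a line of badly approximable slope has logarithmic error for all convex sets at once. Small convex sets on $M$ have Property~A, but they are too numerous to have Property~B, so Theorem~\ref{thm3} does not cover them.

\begin{op}
Can a geodesic on a closed surface of negative curvature have poly-logarithmic error, uniformly over all convex sets of diameter at most~$\rho$?
\end{op}

\end{document}
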